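\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\RR}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
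\numberwithin{equation}{section}

\title[Asymptotics and non-oscillation in real GIT]{Exact asymptotics and non-oscillation in real geometric invariant theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For linear actions of real reductive Lie groups, rational or not, we describe the long-time behaviour of the gradient flow behind the Kempf-Ness Theorem and the Kirwan-Ness stratification. Each flow line in the group is an explicit curve built from iterated logarithms, multiplied by a factor that converges. Moreover, the flow lines do not oscillate with respect to any o-minimal structure, and they all lie in one Hardy field. In particular, the non-oscillation conjecture for analytic gradients holds for the norm squared of the moment map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Kempf-Ness Theorem \cite{KN79}, an orbit of a complex reductive linear group is closed precisely when the norm attains a minimum on it. The theorem of Kirwan and Ness \cite{Kir84}, \cite{Ness84} sorts the vectors of the null cone according to the limit of a gradient flow. Both results hold for real reductive groups \cite{RS90}, \cite{HSS08}, \cite{Lau10}, and B\"ohm and Lafuente \cite{BL} proved them for all linear actions, rational or not. These theorems say where the flow ends, but not how it gets there.

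For quiver representations, Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} discovered that the answer involves $\log t$, $\log\log t$, and so on. Ib\'a\~nez N\'u\~nez \cite{IN} conjectured the same for all complex reductive groups, and Lam \cite{Lam26} recently proved this. These results locate a flow line in the symmetric space up to a bounded error.

In this article we replace the bounded error by a limit, in the group itself and in the full generality of \cite{BL}. We then show that the flow is free of oscillation at all orders, including those which are exponentially small.

Let $V$ be a Euclidean vector space. As in \cite{BL}, a closed subgroup $G\subset\GL(V)$ with Lie algebra $\fg$ is \emph{real reductive} if $G=K\exp(\fp)$, where $K$ consists of the orthogonal maps in $G$ and $\fp$ of the symmetric maps in $\fg$. We fix an $\Ad(K)$-invariant scalar product on $\fg=\fk\oplus\fp$ for which $\fk\perp\fp$ and $\ad(\fp)$ consists of symmetric maps. Define $\mu:V\to\fp$ by
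\[
 \la\mu(w),\xi\ra=\la\xi w,w\ra,\qquad \xi\in\fg .
\]
The moment map and the energy map of \cite{BL} are $\operatorname{m}(w)=\mu(w)/|w|^2$ and $\operatorname{F}=|\operatorname{m}|^2$, and the strata defined by $\operatorname{F}$ are denoted by $\mathcal S_\beta$. The \emph{flow line} of $v\in V$ is the solution $x=x_v:[0,\infty)\to G$ of
\begin{equation}\label{flow}
 \dot x=-\mu(xv)\,x
\end{equation}
with $x(0)=\Id$. It exists for all $t\ge0$ because $|xv|$ does not increase. The curve $xv$ follows the negative gradient of $\frac14|\mu|^2$. After rescaling and a change of time it follows that of $\operatorname{F}$. We set $\ell_0(t)=t$ and $\ell_{j+1}=\log\ell_j$.

\begin{theorem}\label{thmA}
For every $v\in V$ there exist $n\geq0$, non-zero commuting elements $\beta_1,\dots,\beta_n\in\fp$ and $g_\infty\in G$ such that
\begin{equation}\label{expansion}
 x_v(t)=b(t)\,\exp\big(-\ell_1(t)\beta_1-\dots-\ell_n(t)\beta_n\big)\,g_\infty,
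 \qquad \lim_{t\to\infty}b(t)=\Id ,
\end{equation}
and the following holds:
\begin{itemize}
\item[(i)] We have $\int_t^\infty|\dot b|=O(e^{-\eps\ell_n(t)})$ for some $\eps>0$.
\item[(ii)] The $\beta_j$ are pairwise orthogonal and are determined by \eqref{expansion}. The $K$-conjugacy class of $(\beta_1,\dots,\beta_n)$ depends only on the orbit $Gv$, and only finitely many classes occur.
\item[(iii)] The orbit $Gv$ is closed if and only if $n=0$. Otherwise, the limits $\lim_{s\to\infty}\exp(-s\beta_1)g_\infty v$ and $\lim_{t\to\infty}x_v(t)v$ exist and are the same minimal vector. If this vector is zero, then $v\in\mathcal S_\beta$ with $\beta=\beta_1/(2|\beta_1|^2)$.
\end{itemize}
\end{theorem}

Part (iii) singles out a destabilizing direction in \cite[Theorem 1.1]{BL}, in the spirit of \cite{Kem78}. Part (ii) splits each stratum of \cite[Theorem 1.3]{BL} into finitely many invariant pieces. By (ii), $n$ is at most the real rank of $G$, and this bound is attained.

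Theorem \ref{thmA} says nothing about the terms hidden in $b(t)$. Our second result controls all of them. Recall that the semialgebraic sets form an o-minimal structure, and so do the globally subanalytic sets. The Hardy fields in the statement are defined in Appendix \ref{app}.

\begin{theorem}\label{thmB}
Let $\cR$ be any o-minimal expansion of the real field.
\begin{itemize}
\item[(i)] For all $v^1,\dots,v^m\in V$ and every definable $Z\subset\RR\times\End(V)^m$, the set of $t\geq0$ with $(t,x_{v^1}(t),\dots,x_{v^m}(t))\in Z$ is a finite union of points and intervals.
\item[(ii)] If $\cR$ defines the exponential function, then every maximal $\cR$-Hardy field contains the matrix entries of $x_v$ for all $v\in V$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{corF}
Let $\gamma$ be a non-constant negative gradient flow line of $\operatorname{F}$. For every set $Z\subset V$ which is subanalytic, or definable in some o-minimal structure, $\{s\ge0:\gamma(s)\in Z\}$ is a finite union of points and intervals. The unit tangent of $\gamma$ has finite length, and hence a limit.
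\end{corollary}

For a general analytic function, Thom's conjecture that the secants of a gradient trajectory converge was proved in \cite{KMP}. The stronger \emph{non-oscillation conjecture} asks that a trajectory which meets an analytic set infinitely often be contained in it. It is known in some cases of low dimension \cite{San98}, \cite{GS13} and is open in general; see \cite{DJK}. Corollary \ref{corF} proves it for $\operatorname{F}$ in all dimensions. We do not know whether a flow line is itself definable in an o-minimal structure. This does not follow formally from non-oscillation \cite{RSS07}.

The proof of Theorem \ref{thmA} begins by moving $v$ into a normal form, alternating between slices and the stratification. This follows the pattern of \cite{Kir05}, \cite{IN}; reduction to a slice is also the method of \cite{CS14}, \cite{Lam26}. As in \cite{HKKP}, we then compare $x_v$ with an approximate solution. The gain in precision comes from an identity (Lemma \ref{lem_rel}) in which the curvature of the symmetric space cancels. It bounds the non-linear part of the comparison equation by the rate at which the squared distance of two flow lines decreases.

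Theorem \ref{thmB} rests on a general result about differential equations over Hardy fields, Theorem \ref{thm_ode}. Its integral estimates go back to Perron and Levinson \cite{Lev48}. The idea of enlarging a Hardy field by an actual solution of an approximating equation of least complexity is taken from van der Hoeven \cite{vdH09} and from Aschenbrenner, van den Dries and van der Hoeven \cite{ADH}. A related construction is due to Le Gal and Sanz \cite{LGS}. Our argument uses only basic o-minimality, and no theorem from these works.

Sections \ref{sec_ex} and \ref{sec_cx} contain examples and a comparison with the complex case. The normal form is constructed in Section \ref{sec_nf} and the comparison equation in Section \ref{sec_rel}. Theorem \ref{thmA} is proved in Section \ref{sec_asy}, and Theorem \ref{thmB} in Sections \ref{sec_ode} and \ref{sec_osc}. Section \ref{sec_app} gives applications, among them Corollary \ref{corF}.

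For non-negative functions of $t$ we write $f\lesssim g$ if $f=O(g)$ and $f\prec g$ if $f=o(g)$ as $t\to\infty$, and $f\asymp g$ if $f\lesssim g\lesssim f$. \emph{Integrable} and \emph{of finite length} refer to a neighbourhood of $+\infty$. We also set $\phi_j=\dot\ell_j=(\ell_0\cdots\ell_{j-1})^{-1}$, so that $\phi_0=1$.

\section{Examples}\label{sec_ex}

Let $G=\exp(\RR^r)$ act diagonally on $\RR^r$ with weights $e_1+\dots+e_j$, $1\le j\le r$. The vector $v=2^{-1/2}(1,\dots,1)$ is in the normal form of Section \ref{sec_nf}, with $n=r$ and $\beta_j=e_j/2$. Thus the number of logarithms can equal the rank. For $r=2$, the squares $p_1,p_2$ of the coordinates of $x_vv$ satisfy
\[
 \tfrac{d}{dt}\,p_1^{-1}=2\,(1+p_2/p_1),\qquad p_2/p_1\sim1/\log t .
\]
Hence $2tp_1-1\sim-1/\log t=-e^{-\ell_2}$, so the error bound in Theorem \ref{thmA}(i) has the right shape.

Next, let $\GL_m(\RR)$ act on matrices by conjugation, so that $\mu(X)=[X,X^t]$. A non-zero nilpotent matrix is conjugate to $X/2$ for some $\mathfrak{sl}_2$-triple of the form $(X,Y,X^t)$, $Y=[X,X^t]$. This is a normal form with $n=1$ and $\beta_1=Y/4$. For this action the flow thus recovers the Jacobson-Morozov element.

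Finally, let $\GL_m(\RR)$, $m\ge3$, act on $\Lambda^2(\RR^m)^*\otimes\RR^m$ by change of basis, and let $v$ be a nilpotent Lie bracket. Up to a constant factor in time, the scalar products $\la x_v(t)\,\cdot\,,x_v(t)\,\cdot\,\ra$ form the Ricci flow of a left-invariant metric on the corresponding Lie group \cite{Lau11}. By Theorem \ref{thmA}, the length of each non-zero left-invariant vector field is asymptotic to $c\,\ell_0^{\lambda_1}\cdots\ell_{n-1}^{\lambda_n}$ with $c>0$. By Theorem \ref{thmB}, every semialgebraic curvature quantity, for instance the largest sectional curvature, is eventually monotone.

\section{Comparison with the complex case}\label{sec_cx}

A complex reductive group acting holomorphically is real reductive, with $\fp=i\fk$. In this case \cite[Theorems 1.3--1.5]{Lam26} state that the logarithm of the flow line in the symmetric space is a linear combination of the $\ell_j$ with commuting coefficients, plus a bounded term. Theorem \ref{thmA} and Corollary \ref{cor_proj} sharpen this in two ways. The remainder converges, and it does so in $G$, so that the rotation of the flow line in the direction of $K$ is finite as well. We know of no earlier statement of either fact, or of Theorem \ref{thmB}, even for complex groups.

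Lam also identifies the coefficients with the iterated balanced filtration of \cite{IN}, discusses central shifts of the moment map, and treats flows in infinite dimensions. We do not address these topics, and we do not use his results.

\section{Normal forms}\label{sec_nf}

Call a closed subgroup $L\subset G$ \emph{compatible} if $L=(L\cap K)\exp(\fl\cap\fp)$. Such a group is closed under transposition. The centralizer $L^\alpha$ of $\alpha\in\fl\cap\fp$ is again compatible \cite[Lemma B.2]{BL}. If $W\subset V$ is an $L$-invariant subspace, then the image of $L$ in $\GL(W)$ is real reductive, and the role of $\mu$ is played by its orthogonal projection $\mu_L$ to $\fl$. We use two results from \cite{BL}.

\smallskip
\noindent(A) \cite[Theorem 1.1, Lemma 5.1]{BL}. A vector $w\in W$ is minimal for $L$ if and only if $\mu_L(w)=0$. An orbit is closed if and only if it contains a minimal vector. If $Lv$ is not closed, then for some $\alpha\in\fl\cap\fp$ the limit $\lim_{s\to\infty}e^{-s\alpha}v$ exists and has a closed orbit.

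\smallskip
\noindent(B) \cite[Theorem 1.3, Lemmas 7.10 and 7.13, Corollary 9.3]{BL}. Suppose that $v\in W\setminus\{0\}$ and $0\in\overline{Lv}$. Then $v\in\mathcal S_\beta$ for some $0\neq\beta\in\fl\cap\fp$. Let $W^0$ be the eigenspace of $\beta|_W$ for the eigenvalue $|\beta|^2$, and $W^+$ the sum of those for larger eigenvalues. Let $H_\beta=(L^\beta\cap K)\exp(\fl^\beta\cap\fp\cap\beta^\perp)$, a compatible group. Then $Lv$ contains a vector $v^0+v^+\in W^0\oplus W^+$ with $0\notin\overline{H_\beta v^0}$. Each $H_\beta$-minimal vector $w\in W^0$ satisfies $\mu_L(w)=|w|^2\beta$.

\smallskip
We also note that for $\xi\in\fl\cap\fp$,
\begin{equation}\label{stab}
 \xi w=0\quad\Longrightarrow\quad \la\xi,\mu_L(w)\ra=0\ \text{ and }\ [\xi,\mu_L(w)]=0 .
\end{equation}
Indeed, with $\kappa=[\xi,\mu_L(w)]$ we have $|\kappa|^2=\la[\xi,\kappa]w,w\ra=0$.

\begin{lemma}\label{lem_slice}
For $v\in W$ there exist a minimal vector $w\in\overline{Lv}$ and $v'\in W\cap(\fl w)^\perp$ such that $w+v'\in Lv$ and $0\in\overline{L_wv'}$. The stabilizer $L_w$ is compatible. If $Lv$ is closed, we can take $v'=0$.
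\end{lemma}

\begin{proof}
Let $w$ be minimal and $ke^\xi w=w$, with $k\in L\cap K$ and $\xi\in\fl\cap\fp$. The convex function $s\mapsto|e^{s\xi}w|^2$ has its minimum at both $0$ and $1$, so $\xi w=0$ and $kw=w$. Thus $L_w$ is compatible, and it preserves $S=W\cap(\fl w)^\perp$.

Suppose that $Lv$ is not closed, and let $w'=\lim e^{-s\alpha}v$ be as in (A). Choose $w$ of least norm in $\overline{L^\alpha w'}\subset Lw'$. Since $\alpha w=0$, we have $\mu_L(w)\in\fl^\alpha$ by \eqref{stab}, while $\mu_L(w)\perp\fl^\alpha$ by the choice of $w$. So $w$ is minimal for $L$. The closed orbit $Lw$ is embedded, and its points near $w$ are uniquely of the form $\exp(\xi)w$ with small $\xi\in\fl\cap\fl_w^\perp$. Such a point is annihilated by $\alpha$ only if $[\alpha,\xi]=0$. Hence $w\in L^\alpha w'$, and after acting with $L^\alpha$ we may assume that $w'=w$.

Now $v\in w+W^{>0}$, where $W^{>0}$ is the sum of the positive eigenspaces of $\alpha$. Let $\fu\subset\fl$ be the sum of the positive eigenspaces of $\ad\alpha$. Then $W^{>0}=\fu w\oplus(S\cap W^{>0})$. Therefore the map
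\[
 \fu\times(S\cap W^{>0})\to w+W^{>0},\qquad(\xi,v')\mapsto\exp(\xi)(w+v'),
\]
is a submersion at the origin, and its image contains $e^{-s\alpha}v$ for large $s$. The corresponding $v'$ has the required properties, because $\alpha\in\fl_w$.
\end{proof}

\begin{definition}\label{def_nf}
A vector $v=\sum_{j=0}^n(w_j+\eta_j)$ is in \emph{normal form} if there are compatible groups $G=G_0\supset\dots\supset G_{n+1}$ and $G_j$-invariant subspaces $V=V_0\supset\dots\supset V_{n+1}$ with the following properties for $0\le j\le n$. Here $\fg_j=\fk_j\oplus\fp_j$ is the Lie algebra of $G_j$, and $\beta_j=\mu_{G_j}(w_j)$.
\begin{itemize}
\item[(a)] We have $w_j,\eta_j\in V_j$ and $V_{j+1}\perp\fg_jw_j$.
\item[(b)] The group $G_{j+1}$ fixes $w_j$ and centralizes $\beta_j$, and $\fp_{j+1}=\{\xi\in\fp_j:\xi w_j=0\}$.
\item[(c)] We have $\beta_0=0$ and $\eta_0=0$. For $j\geq1$, $w_j\neq0$, the map $\beta_j$ acts as $\frac12$ on $\RR w_j+V_{j+1}$, and $\eta_j$ lies in the sum of the eigenspaces of $\beta_j|_{V_j}$ with eigenvalues greater than $\frac12$.
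\end{itemize}
\end{definition}

By (b) and \eqref{stab}, $\beta_j$ commutes with $\fp_{j+1}$ and is orthogonal to it. So $\beta_1,\dots,\beta_n$ are non-zero, commuting and pairwise orthogonal.

\begin{proposition}\label{prop_nf}
Every orbit contains a vector in normal form. It can be chosen with $n=0$ if the orbit is closed, and with $v\in\mathcal S_{\beta_1/(2|\beta_1|^2)}$ if the orbit is non-zero and lies in the null cone. Up to conjugation by $K$, only finitely many sequences $(\beta_1,\dots,\beta_n)$ arise from normal forms.
\end{proposition}

\begin{proof}
Lemma \ref{lem_slice} gives a vector $w_0+v_1$ in the orbit. Put $G_1=G_{w_0}$ and $V_1=(\fg w_0)^\perp$. Suppose inductively that the orbit contains $\sum_{i<j}(w_i+\eta_i)+v_j$, where $v_j\in V_j$ and $0\in\overline{G_jv_j}$. If $v_j=0$ we stop. Otherwise we may move $v_j$ within its $G_j$-orbit, since this fixes the $w_i$ and preserves the conditions on the $\eta_i$.

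Apply (B) to $G_j$ and $V_j$, and then Lemma \ref{lem_slice} to $H_\beta$ and $v^0$. We obtain $v_j=w_j+v_{j+1}+\eta_j$, where $0\neq w_j\in W^0$ is $H_\beta$-minimal and $\eta_j\in W^+$. Acting with $\exp(\RR\beta)$, we arrange that $|w_j|^2=1/(2|\beta|^2)$. Then $\beta_j=\beta/(2|\beta|^2)$ acts on $W^0$ as $\frac12$. Put
\[
 G_{j+1}=(H_\beta)_{w_j},\qquad V_{j+1}=W^0\cap(\mathfrak h_\beta w_j+\RR w_j)^\perp .
\]
The vector $v_{j+1}$ lies in the null cone of $G_{j+1}$, so it is orthogonal to the fixed vector $w_j$ and lies in $V_{j+1}$. The non-zero eigenspaces of $\ad\beta$ map $w_j$ into $(W^0)^\perp$, which gives (a). Property (b) follows from \eqref{stab}. The process ends because $\beta_j\in\fp_j\setminus\fp_{j+1}$. In the null cone we have $w_0=0$ and $G_1=G$, which gives the claim about the stratum.

By \cite[Proposition A.1]{BL} we may assume that all $\beta_j$ lie in a fixed maximal abelian subspace $\ft\subset\fp$. Let $\Lambda_j\subset\ft$ be the set of weights that occur in $w_j$. By (b), $\ft\cap\fp_j$ is the orthogonal complement of $\Lambda_0\cup\dots\cup\Lambda_{j-1}$ in $\ft$. For $j\geq 1$, the element $\beta_j$ lies in the span of the projection of $\Lambda_j$ to this space, and $\la\beta_j,\alpha\ra=\frac12$ for all $\alpha\in\Lambda_j$. These conditions determine $\beta_j$. As there are finitely many weights and $n\leq\dim\ft$, the last claim follows.
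\end{proof}

\section{The relative flow equation}\label{sec_rel}

Let $x$ solve \eqref{flow}, with any initial value in $G$, and let $y$ be a $C^1$ curve in $G$. We write
\begin{equation}\label{setting}
 w=yv,\qquad \rho=\dot yy^{-1}+\mu(w),\qquad h=xy^{-1}=ke^u,\qquad a=\ad u,
\end{equation}
with $k\in K$ and $u\in\fp$. Thus $\rho=\rho_\fk+\rho_\fp$ measures the failure of $y$ to solve \eqref{flow}. Define a symmetric map $A$ of $\fp$ by $\la A\xi,\xi'\ra=2\la\xi w,\xi'w\ra$. Substituting $x=ke^uy$ in \eqref{flow} and using the $K$-equivariance of $\mu$ gives
\begin{equation}\label{star}
 k^{-1}\dot k+\frac{e^a-1}{a}\,\dot u+e^a\big(\rho-\mu(w)\big)=-\mu(e^uw).
\end{equation}

\begin{lemma}\label{lem_rel}
With $M(u)=a\coth a$ we have
\begin{equation}\label{rel}
 \dot u=-Au-Q(u)-M(u)\rho_\fp-[u,\rho_\fk],
\end{equation}
where
\[
 Q(u)=4\int_0^1\frac{\sinh((1-s)a)}{\sinh a}\;\mu(e^{su}uw)\,ds .
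\]
In particular, $Q(u)$ is a quadratic map of the vector $uw$, with coefficients that depend smoothly on $u$ alone. Moreover,
\begin{equation}\label{energy}
 \la\dot u,u\ra=-\la u(e^{2u}-\Id)w,w\ra-\la\rho,u\ra .
\end{equation}
\end{lemma}

\begin{proof}
The $\fp$-component of \eqref{star} is
\begin{equation}\label{ppart}
 \frac{\sinh a}{a}\,\dot u=\cosh(a)\mu(w)-\mu(e^uw)-\cosh(a)\rho_\fp-\sinh(a)\rho_\fk .
\end{equation}
Pairing with $u\in\ker a$ gives \eqref{energy}. Now fix $t$ and put $z=e^{su}w$ and $\Gamma(s)=\mu(z)$. For $\xi\in\fp$,
\begin{align*}
 \la\Gamma'',\xi\ra&=2\la\xi z,u^2z\ra+2\la\xi uz,uz\ra,\\
 \la a^2\Gamma,\xi\ra&=\la(u^2\xi-2u\xi u+\xi u^2)z,z\ra=2\la\xi z,u^2z\ra-2\la\xi uz,uz\ra .
\end{align*}
Hence $\Gamma''-a^2\Gamma=4\mu(e^{su}uw)$, with $\Gamma(0)=\mu(w)$ and $\Gamma'(0)=Au$. Variation of constants yields
\[
 \mu(e^uw)=\cosh(a)\mu(w)+\frac{\sinh a}{a}\big(Au+Q(u)\big).
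\]
Inserting this in \eqref{ppart} proves \eqref{rel}.
\end{proof}

\section{Asymptotics of the flow}\label{sec_asy}

In this section $v$ is in normal form and $x$ solves \eqref{flow} with any initial value in $G$. We use the notation \eqref{setting} for
\[
 y=\exp\Big(-\sum_{j=1}^n\ell_j\beta_j\Big).
\]
Then $\rho=\mu(w)-\beta(t)\in\fp$, where $\beta(t)=\sum_j\phi_j\beta_j$.

For $j\le n$ let $\fq_j$ be the orthogonal complement of $\fp_{j+1}$ in $\fp_j$, and let $\fq_{n+1}=\fp_{n+1}$. We write $u=u_0+\dots+u_{n+1}$ accordingly, and put
\[
 u_{>j}=\sum_{i>j}u_i\in\fp_{j+1},\qquad E=\sum_{j=0}^n\phi_j|u_j|^2 .
\]
Let $\fq_j^0$ be the centralizer of $\beta_j$ in $\fq_j$. Its orthogonal complement in $\fq_j$ is $[\beta_j,\fk_j]$. Consequently:
\begin{equation}\label{eig}
 \parbox{0.85\textwidth}{If $z,z'$ lie in the same eigenspace of $\beta_j$, then the linear form $\xi\mapsto\la\xi z,z'\ra$ on $\fq_j$ is represented by an element of $\fq_j^0$.}
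\end{equation}

Put $z_j=y\sum_{i\ge j}(w_i+\eta_i)\in V_j$, so that $z_{n+1}=0$. The vector $\hat w_j=\sqrt{\phi_j}\,w_j+z_{j+1}$ lies in an eigenspace of $\beta_j$. For small $\eps\in(0,\frac12]$ let
\[
 \delta=\phi_ne^{-\eps\ell_n},
\]
an integrable function. We may decrease $\eps$ later, since this only weakens the estimates. Definition \ref{def_nf} gives, for $j\le n$,
\begin{equation}\label{sizes}
 yw_j=\sqrt{\phi_j}\,w_j,\qquad
 |y\eta_j|\lesssim\sqrt{\phi_j}\,e^{-\eps\ell_j}\lesssim\delta/\sqrt{\phi_j}\le\sqrt\delta,\qquad
 |z_j|\lesssim\sqrt{\phi_j}.
\end{equation}
For $j<n$ we have $\phi_{j+1}^2=\phi_j^2/\ell_j^2\lesssim\phi_j\delta$, and therefore
\begin{equation}\label{cross}
 \phi_{j+1}|u_j|\lesssim\sqrt{E\delta}\qquad(j<n).
\end{equation}
Finally, for $j\le n$,
\begin{equation}\label{wdec}
 w=\sum_{i<j}\sqrt{\phi_i}\,w_i+\hat w_j+O\big(\delta/\sqrt{\phi_j}\big),
\end{equation}
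and $\fp_j$ annihilates the first sum.

\begin{lemma}\label{lem_est}
The following holds.
\begin{itemize}
\item[(i)] Uniformly in $u\in\fp$ we have $|uw|^2+\delta|u|^2\asymp E+\delta|u|^2$.
\item[(ii)] We have $\rho=\sum_{j<n}r_j+O(\delta)$, where $r_j$ is the $\fq_j$-component of $\mu(z_{j+1})$. It lies in $\fq_j^0$, and $|r_j|\lesssim\phi_{j+1}$.
\item[(iii)] For bounded $u\in\fp$, $j\le n$ and unit vectors $\xi\in\fq_j$,
\[
 \la uw,\xi w\ra=\la u_j\hat w_j,\xi\hat w_j\ra+\la u_{>j}z_{j+1},\xi z_{j+1}\ra+O(E+\delta).
\]
For unit vectors $\xi\in\fq_{n+1}$ the left-hand side is $O(E+\delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{sizes} and \eqref{wdec},
\[
 uw=\sum_{j\le n}\sqrt{\phi_j}\,\big(u_jw_j+o(1)|u_j|\big)+O(\sqrt\delta\,|u|).
\]
The subspaces $\fg_jw_j\subset V_j\cap V_{j+1}^\perp$ are mutually orthogonal, and $\xi\mapsto\xi w_j$ is injective on $\fq_j$. This gives (i).

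For a unit vector $\xi\in\fq_j$ with $j\le n$, equation \eqref{wdec} and $\xi w_j\perp z_{j+1}$ give
\[
 \la\mu(w),\xi\ra=\la\xi\hat w_j,\hat w_j\ra+O(\delta)=\phi_j\la\beta_j,\xi\ra+\la\xi z_{j+1},z_{j+1}\ra+O(\delta).
\]
The first term equals $\la\beta(t),\xi\ra$, because $\beta_i\in\fq_i$ for all $i$. For $\xi\in\fq_{n+1}$ we have $\la\mu(w),\xi\ra=O(\delta)$ and $\la\beta(t),\xi\ra=0$. Together with \eqref{eig}, this proves (ii).

To prove (iii), note first that \eqref{wdec} gives
\[
 \la(u_j+u_{>j})w,\xi w\ra=\la(u_j+u_{>j})\hat w_j,\xi\hat w_j\ra+O(\delta).
\]
Here $u_{>j}\hat w_j=u_{>j}z_{j+1}$ lies in $V_{j+1}$, so it is orthogonal to $\xi w_j$. This accounts for the two main terms. For $i<j$ we have
\[
 u_iw=\sqrt{\phi_i}\,u_iw_i+O\big(|u_i|\sqrt{\phi_{i+1}}\big),\qquad
 \xi w=\xi z_j+O(\sqrt\delta),\qquad|\xi w|\lesssim\sqrt{\phi_{i+1}} .
\]
Since $\xi z_j\in V_j$ is orthogonal to $u_iw_i$, we get
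\[
 |\la u_iw,\xi w\ra|\lesssim|u_i|\big(\sqrt{\phi_i\delta}+\phi_{i+1}\big)\lesssim\sqrt{E\delta}.
\]
The last assertion follows from (i) and $|\xi w|\lesssim\sqrt\delta$.
\end{proof}

From now on $u=u(t)$ is again the curve defined by \eqref{setting}.

\begin{lemma}\label{lem_sys}
The curve $u$ is bounded, $E$ is integrable, and
\begin{equation}\label{system}
 \dot u_j=-\phi_jA_ju_j+\phi_{j+1}s_j+O(E+\delta)\quad(j\le n),\qquad
 \dot u_{n+1}=O(E+\delta).
\end{equation}
Here $A_j(t)$ is the symmetric map of $\fq_j$ given by $\la A_j\xi,\xi'\ra=2\phi_j^{-1}\la\xi\hat w_j,\xi'\hat w_j\ra$. It preserves $\fq_j^0$ and converges to a positive definite map. We have $s_n=0$, and for $j<n$ the term $s_j\in\fq_j^0$ is a smooth function of $u_{>j}$ and of the bounded vector $p_j=z_{j+1}/\sqrt{\phi_{j+1}}$.
\end{lemma}

\begin{proof}
For real $s$ we have $s(e^{2s}-1)\geq s^2/(1+|s|)$. By Lemma \ref{lem_est} and \eqref{cross},
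\[
 |\la\rho,u\ra|\lesssim\sqrt{E\delta}+\delta|u|\lesssim\sqrt\delta\,|uw|+\delta|u|.
\]
So \eqref{energy} yields, for some $c,C>0$,
\[
 \tfrac{d}{dt}|u|^2\le-c\,\frac{|uw|^2}{1+|u|}+C\delta\,(1+|u|).
\]
Hence $u$ is bounded, and $|uw|^2$ and $E$ are integrable.

Now consider \eqref{rel}. We have $\rho_\fk=0$ and $Q(u)=O(|uw|^2)=O(E+\delta)$. By \eqref{cross},
\[
 M(u)r_j=M(u_{>j})r_j+O(\sqrt{E\delta}).
\]
The symmetric map $\ad u_{>j}$ preserves both $\fg_{j+1}$ and the centralizer of $\beta_j$ in $\fg_j$. Therefore the even function $M(u_{>j})$ of it preserves $\fq_j^0$. With Lemma \ref{lem_est} we obtain \eqref{system}, where
\[
 \phi_{j+1}\la s_j,\xi\ra=-2\la u_{>j}z_{j+1},\xi z_{j+1}\ra-\la M(u_{>j})r_j,\xi\ra,\qquad\xi\in\fq_j,\ j<n .
\]
The remaining claims follow from \eqref{eig} and $\hat w_j/\sqrt{\phi_j}\to w_j$.
\end{proof}

\begin{lemma}\label{lem_rate}
After decreasing $\eps$, we have $E\lesssim\delta$ and $|uw|^2\lesssim\delta$.
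\end{lemma}

\begin{proof}
Put $\Theta_j=\phi_j|u_j|^2/\phi_n$ and $\Theta=\max_{j\le n}\Theta_j$. Since $E$ is integrable and $\phi_n$ is not, $\liminf\Theta=0$. The logarithmic derivative of $\phi_j/\phi_n$ is $o(\phi_j)$, and $|\phi_{j+1}s_j|\lesssim\sqrt{\phi_j\delta}$. So \eqref{system} and Young's inequality give constants $c,C>0$ such that, for large $t$,
\[
 \dot\Theta_j\le\phi_j\big(-2c\,\Theta_j+Ce^{-\eps\ell_n}+C\Theta^2\big).
\]
Decrease $\eps$ so that $\eps<c$, and put $\vartheta=c/(2C)$. Choose $T$ large with $\Theta(T)<\vartheta$ and $Ce^{-\eps\ell_n(T)}\le c\vartheta/2$. Let $B(t)=\vartheta e^{-\eps(\ell_n(t)-\ell_n(T))}$. At a first time $t>T$ with $\Theta_j=\Theta=B$ we would have
\[
 \dot\Theta_j\le-c\phi_jB<-\eps\phi_nB=\dot B,
\]
which is impossible. So $\Theta<B$ on $[T,\infty)$, and $E\lesssim\delta$. The bound on $|uw|$ follows from Lemma \ref{lem_est}(i).
\end{proof}

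\begin{proposition}\label{prop_length}
We have
\[
 \int_t^\infty\big(|\dot u|+|\dot k|+|[u,\beta(\cdot)]|\big)\lesssim e^{-\eps\ell_n/2}.
\]
In particular $h\to k_\infty e^{u_\infty}$, with $k_\infty\in K$ and $u_\infty\in\fp_{n+1}$. Moreover, $\mu(e^uw)-\beta(t)$ is integrable.
\end{proposition}

\begin{proof}
Put $\bar u_n=0$ and $\bar u_j=\ell_j^{-1}A_j^{-1}s_j\in\fq_j^0$ for $j<n$. By \eqref{system} and Lemma \ref{lem_rate},
\[
 \dot u_j=-\phi_jA_jd_j+O(\delta),\qquad d_j:=u_j-\bar u_j .
\]
Let $j<n$. Then $|\dot u_{>j}|\lesssim\phi_{j+1}$. Also $|\dot p_j|\lesssim\phi_{j+1}$, because $\beta_1,\dots,\beta_j$ act on $V_{j+1}$ as $\frac12$ and their contribution is divided out in $p_j$. Since $\hat w_j/\sqrt{\phi_j}=w_j+\ell_j^{-1/2}p_j$, it follows that $|\dot A_j|+|\dot s_j|\lesssim\phi_{j+1}$. Hence $|\dot{\bar u}_j|\lesssim\phi_{j+1}/\ell_j\lesssim\delta$.

Thus $\frac d{dt}|d_j|\le-c\phi_j|d_j|+C\delta$ almost everywhere, for all $j\le n$. Since $|d_j|\lesssim e^{-\eps\ell_n/2}$ by Lemma \ref{lem_rate}, integration gives $\int_t^\infty\phi_j|d_j|\lesssim e^{-\eps\ell_n/2}$.

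Next, $u_{>j}$ and $\bar u_j$ commute with $\beta_j$, and $\phi_j|u_i|\lesssim\delta$ for $i<j$ by \eqref{cross}. Therefore
\[
 |\dot u|+|[u,\beta(t)]|\lesssim\delta+\sum_{j\le n}\phi_j|d_j| .
\]
Finally, \eqref{star} reads
\[
 k^{-1}\dot k+\big(\mu(e^uw)-\beta(t)\big)=\frac{e^a-1}{a}\big([u,\beta(t)]-\dot u\big).
\]
The two summands on the left lie in $\fk$ and $\fp$, respectively, so both satisfy the same bound. We have $u_\infty\in\fp_{n+1}$ because $u_j\to0$ for $j\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Choose $g_0\in G$ such that $g_0v$ is in normal form, as in Proposition \ref{prop_nf}. The curve $x_vg_0^{-1}$ solves \eqref{flow} for the vector $g_0v$, so $x_v=hyg_0$ with $h$ as in Proposition \ref{prop_length}. Since $u_\infty$ commutes with $y$, we obtain \eqref{expansion} and (i) with
\[
 b=he^{-u_\infty}k_\infty^{-1},\qquad g_\infty=k_\infty e^{u_\infty}g_0,
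\]
and with $\Ad(k_\infty)\beta_j$ in place of $\beta_j$. The same normal form serves for all vectors in the orbit.

To see uniqueness, consider two expansions \eqref{expansion}, and add zeros so that they have the same length. Let $P_\lambda$ and $P'_{\lambda'}$ be the joint eigenprojections of the two sequences. Then
\[
 e^{\sum_j(\lambda'_j-\lambda_j)\ell_j}\,P_\lambda\,g_\infty(g'_\infty)^{-1}P'_{\lambda'}
 =P_\lambda\,b^{-1}b'\,P'_{\lambda'}\longrightarrow P_\lambda P'_{\lambda'} .
\]
For $\lambda\neq\lambda'$ the scalar factor tends to $0$ or $\infty$, so $P_\lambda P'_{\lambda'}=0$. Hence the sequences coincide, and (ii) follows from Proposition \ref{prop_nf}.

If $n=0$, then $g_0v=w_0$ is minimal and the orbit is closed. If $n\geq1$, both limits in (iii) equal $k_\infty w_0$. The rest of (iii) is contained in Proposition \ref{prop_nf}.
\end{proof}

\section{Differential equations over Hardy fields}\label{sec_ode}

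In this section $\cR$ is an o-minimal expansion of the real exponential field, and $\cH$ is a maximal $\cR$-Hardy field. We use the notions of $\cH$-set and $\cH$-map from Appendix \ref{app}. The letters $x$ and $y$ here denote curves in $\RR^N$.

\begin{theorem}\label{thm_ode}
Let $b_i,\lambda_i,\theta\in\cH$ with $\lambda_i>0$ and $\theta\geq0$, where $1\le i\le N$. Let $f$ be an $\cH$-map such that, for large $t$,
\[
 |f_i(t,z)-f_i(t,z')|\le\lambda_i(t)\,|z-z'|\qquad\text{for all }z,z'\in\RR^N .
\]
Assume that each index $i$ is of one of two types:
\begin{itemize}
\item[(S)] $\lambda_i$ is integrable;
\item[(F)] $b_i$ is positive and not integrable, $\lambda_i\prec b_i$, $\theta>0$, and $-\dot\theta/\theta\le b_i/2$.
\end{itemize}
Then for every bounded solution $x$ of
\[
 \dot x_i=-b_ix_i+f_i(t,x),\qquad1\le i\le N,
\]
there is $y\in\cH^N$ with $|x-y|\lesssim\theta$. In particular, if all indices are of type {\rm(S)}, then $x\in\cH^N$.
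\end{theorem}

\begin{proof}
Let $J_i=\exp(-\int b_i)\in\cH$. The equation $\dot\zeta+b_i\zeta=g$ has the \emph{backward} solution and the \emph{forward} solution
\[
 P_ig=-J_i\int_t^\infty g/J_i\qquad\text{and}\qquad P_ig=J_i\int_T^tg/J_i .
\]
Let $0<\sigma\in\cH$ with $\theta\lesssim\sigma$. We claim that for each $\kappa>0$ and all large $T$,
\begin{equation}\label{green}
 |P_i(\lambda_i\sigma)|\le\kappa\sigma\quad\text{on }[T,\infty).
\end{equation}
This is asserted for the backward solution if $\sigma\lesssim J_i$, and for the forward solution if $J_i\lesssim\sigma$.

The quotient $\sigma/J_i$ is eventually monotone. So, for large $T$, its values on the domain of integration are at most twice its value at $t$. This proves \eqref{green} for type (S). For type (F) we have $J_i\to0$ and $J_i^{1/2}\lesssim\theta\lesssim\sigma$, so only the forward solution occurs. Also $-\dot\sigma/\sigma\le\frac34b_i$, since otherwise $\sigma\lesssim J_i^{3/4}$. Hence $\frac d{dt}(\sigma/J_i)\geq\frac14b_i\sigma/J_i$, and \eqref{green} follows from $\lambda_i\prec b_i$.

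Suppose that the theorem fails. Let $\cI$ be the set of all positive $\sigma\in\cH$ such that $\theta\lesssim\sigma$ and $|x-y|\lesssim\sigma$ for some $y\in\cH^N$. This set is not empty, and $\theta\prec\sigma$ for all $\sigma\in\cI$.

\smallskip
\emph{Step 1. For each $\sigma\in\cI$ there is $\sigma'\in\cI$ with $\sigma'\prec\sigma$.}
Let $y\in\cH^N$ with $|x-y|\lesssim\sigma$. Use the backward solution if $\sigma\lesssim J_i$ and the forward one if $J_i\prec\sigma$, and put
\begin{equation}\label{picard}
 y_i^+=x_i+P_i\big(f_i(t,y)-f_i(t,x)\big).
\end{equation}
Then $\dot y_i^++b_iy_i^+=f_i(t,y)\in\cH$, so $y_i^+\in\cH$ by Corollary \ref{cor_lin}. Likewise $\sigma_i'=|P_i(\lambda_i\sigma)|$ lies in $\cH$, and $|y_i^+-x_i|\lesssim\sigma'_i$ for large $T$. Changing $T$ changes a forward solution by a multiple of $J_i\prec\sigma$. Hence \eqref{green} gives $\sigma_i'\prec\sigma$, and we take $\sigma'=\theta+\sum_i\sigma_i'$.

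\smallskip
By Step 1 we can fix $\sigma_0\in\cI$ such that, for each $i$, either $\sigma_0\prec J_i$, or $J_i\prec\sigma$ for all $\sigma\in\cI$. From now on $P_i$ is the backward solution in the first case and the forward solution in the second. Let $J$ be the sum of the $J_i$ over the forward indices. Call $\sigma\in\cH$, $\sigma\geq0$, \emph{good} if $\theta+J\lesssim\sigma\lesssim\sigma_0$. Then \eqref{green} holds for all good $\sigma$, and every $\sigma\in\cI$ with $\sigma\lesssim\sigma_0$ is good.

\smallskip
\emph{Step 2. Let $\sigma$ be good. Let $\zeta=(\zeta_i)$ be a locally absolutely continuous curve, indexed by a subset of $\{1,\dots,N\}$. If $|\zeta|\lesssim\sigma_0$ and $|\dot\zeta_i+b_i\zeta_i|\lesssim\lambda_i(|\zeta|+\sigma)$, then $|\zeta|\lesssim\sigma$.}
Put $g_i=\dot\zeta_i+b_i\zeta_i$. Then $\zeta_i-P_ig_i$ is a multiple of $J_i$. For backward indices it vanishes, because it is $O(\sigma_0)$. For $s>0$, the number
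\[
 q_s=\sup_{t\geq T}\frac{|\zeta|}{\sigma+s\sigma_0}
\]
is finite. Apply \eqref{green} to $\sigma$ and $\sigma_0$, with $\kappa$ small. Since $J\lesssim\sigma$, we get $q_s\le C+\frac12(q_s+1)$, where $C$ and $T$ do not depend on $s$. Now let $s\to0$.

\smallskip
\emph{Step 3. There is $\tilde x\in\cH^N$ with $|x-\tilde x|\lesssim\sigma$ for all $\sigma\in\cI$.}
Call an $\cH$-set $Y_t\subset\RR^N$ \emph{adherent} if for each $\sigma\in\cI$ there is $y\in\cH^N$ with $y(t)\in Y_t$ and $|x-y|\lesssim\sigma$. For example, $\RR^N$ is adherent. If a finite union is adherent, then so is one of its members.

Choose an adherent set $Y$ of least dimension $d$. If $d=0$, we may assume that $Y_t$ is a single point, and we are done. Otherwise, decompose $Y$ into $C^1$ cells. Split those of dimension $d$ according to which Pl\"ucker coordinate of the tangent space has the largest absolute value, and decompose once more. By minimality, an adherent piece has dimension $d$. So after permuting the coordinates we may assume that $Y_t$ is the graph of a $C^1$ map $\psi_t:U_t\to\RR^{N-d}$, where $U_t\subset\RR^d$ is open and all partial derivatives of $\psi_t$ are bounded by $1$. Let $\pi:\RR^N\to\RR^d$ be the projection.

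The frontier $\overline{Y_t}\setminus Y_t$ has dimension less than $d$. So there is $\sigma_1\in\cI$ such that no $y\in\cH^N$ on the frontier satisfies $|x-y|\lesssim\sigma_1$. By Step 1 there is $y^0\in\cH^N$ on $Y$ with $|x-y^0|\prec\sigma_1$. The closed ball $B_t$ of radius $\sigma_1(t)$ about $\pi y^0(t)$ is eventually contained in $U_t$. Indeed, a segment in $B_t$ from the centre to the first point outside $U_t$ would lift to a path in $Y_t$ of length $O(\sigma_1)$ that ends on the frontier. By definable choice this would contradict the choice of $\sigma_1$.

Let $\Psi_t(\zeta)=(\zeta,\psi_t(\zeta'))$, where $\zeta'$ is the point of $B_t$ nearest to $\zeta\in\RR^d$. This is an $\cH$-map with a Lipschitz constant independent of $t$. We have
\[
 |x-\Psi_t(\pi x)|\lesssim\sigma\qquad\text{for all }\sigma\in\cI .
\]
To see this, we may assume that $\sigma\prec\sigma_1$. Then any $y\in\cH^N$ on $Y$ with $|x-y|\lesssim\sigma$ satisfies $y=\Psi_t(\pi y)$.

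Now consider the equations
\[
 \zeta_i=P_i\big(f_i(t,\Psi_t(\pi x+\zeta))-f_i(t,x)\big),\qquad1\le i\le d .
\]
For large $T$, by \eqref{green}, the right-hand side is a contraction of the space of continuous curves $\zeta$ on $[T,\infty)$ with finite norm $\sup|\zeta|/\sigma_0$. By Step 2, its fixed point satisfies $|\zeta|\lesssim\sigma$ for all $\sigma\in\cI$. The curve $\chi=\pi x+\zeta$ therefore solves
\[
 \dot\chi_i=-b_i\chi_i+f_i(t,\Psi_t(\chi)),\qquad1\le i\le d,
\]
almost everywhere, and $\tilde x=\Psi_t(\chi)$ satisfies $|x-\tilde x|\lesssim\sigma$ for all $\sigma\in\cI$.

It remains to show that $\chi\in\cH^d$. Let $Z_t\subset\RR^d$ be an $\cH$-set of dimension less than $d$, and suppose that $\chi(t)\in Z_t$ for arbitrarily large $t$. Let $\sigma\in\cI$ and $y\in\cH^N$ with $|x-y|\lesssim\sigma$. For some constant $C$, the set $\Psi_t(Z_t)$ contains a point within $C\sigma(t)$ of $y(t)$ for arbitrarily large $t$, and hence for all large $t$. By definable choice, $\Psi_t(Z_t)$ is adherent. This contradicts the minimality of $d$. So $\chi\in\cH^d$ by Lemma \ref{lem_ext}, and $\tilde x\in\cH^N$.

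\smallskip
\emph{Step 4.} Define $y^+\in\cH^N$ by \eqref{picard} with $y=\tilde x$ and $\sigma=\sigma_0$, and put $\zeta=y^+-x$. Then $|\zeta|\lesssim\sigma_0$ and
\[
 |\dot\zeta_i+b_i\zeta_i|\le\lambda_i|x-\tilde x| .
\]
By Steps 2 and 3, $|\zeta|\lesssim\sigma$ for all $\sigma\in\cI$. Hence $\sigma_*=|y^+-\tilde x|+\theta+J\in\cH$ is good, and $\sigma_*\lesssim\sigma$ for all $\sigma\in\cI$. Since $|x-\tilde x|\le|\zeta|+\sigma_*$, Step 2 applies once more and gives $|x-y^+|\lesssim\sigma_*$. If $\sigma_*=0$, the theorem holds after all. If $\sigma_*>0$, then $\sigma_*\in\cI$, which contradicts Step 1.
\end{proof}

\section{Non-oscillation}\label{sec_osc}

Let $\cH$ be as in Section \ref{sec_ode}. Let $v$ be in normal form, and let $x$ solve \eqref{flow}. We approximate $x$ by curves with entries in $\cH$, removing one logarithm at a time.

\begin{definition}
A curve $y$ in $G$ with entries in $\cH$ is an \emph{approximation of level $j$}, $0\le j\le n$, if in the notation \eqref{setting} the curve $h$ has finite length and, for some $\eps>0$,
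\[
 |u|\lesssim e^{-\eps\ell_j},\qquad|uw|\lesssim\sqrt{\phi_j}\,e^{-\eps\ell_j}.
\]
\end{definition}

It is equivalent to require these two estimates with $h^th-\Id=e^{2u}-\Id$ in place of $u$. Suppose that we replace $y$ by $\tilde y=e^{\tilde u}y$, where $\tilde u\in\fp$ is bounded and has entries in $\cH$. Then $\tilde h=he^{-\tilde u}$ has finite length if $h$ does, and
\begin{equation}\label{rebase}
 \tilde h^t\tilde h-\Id=e^{-\tilde u}(e^{2u}-e^{2\tilde u})e^{-\tilde u},\qquad
 (\tilde h^t\tilde h-\Id)\tilde yv=e^{-\tilde u}(e^{2u}-e^{2\tilde u})w .
\end{equation}
Apply this to the curve $y$ of Section \ref{sec_asy} and $\tilde u=u_\infty$. Since $|uw|+|u_\infty w|\lesssim\sqrt\delta$, Proposition \ref{prop_length} shows that an approximation of level $n$ exists.

\begin{lemma}\label{lem_step}
Let $y$ be an approximation of level $j$. If $j\geq1$, there is an approximation of level $j-1$. If $j=0$, the entries of $u$ lie in $\cH$.
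\end{lemma}

\begin{proof}
Put $\phi=\phi_j$ and $\sigma=e^{-\eps\ell_j}$, so that $\sigma\phi$ is integrable. On $\End(V)$ consider the time-dependent norm
\[
 \|X\|=|X|_{\rm op}+\phi^{-1/2}\big(|Xw|+|X^tw|\big).
\]
It is submultiplicative, and $\|u\|\lesssim\sigma$. Let $\|\rho\|_*\in\cH$ be the supremum of $\la\rho,\xi\ra$ over all $\xi\in\fg$ with $\|\xi\|\le1$.

We first show that $\|\rho\|_*$ is integrable. Applying $e^{-a}$ to \eqref{star} gives $h^{-1}\dot h+\rho=\mu(w)-e^{-a}\mu(e^uw)$. Hence, for $\xi\in\fg$,
\[
 \la h^{-1}\dot h+\rho,\xi\ra=-\la(e^{2u}-\Id)w,\xi^tw\ra ,
\]
and so $\|\rho\|_*\lesssim|\dot h|+\sigma\phi$.

Write \eqref{rel} as $\dot u=-Au+R(t,u)$. By \eqref{ppart} and the spectral theorem, $R$ is an $\cH$-map. For $u',u''\in\fp$ of norm $\|\cdot\|\lesssim\sigma$ and $\xi\in\fp$, we claim that
\begin{equation}\label{lip}
 |\la R(t,u')-R(t,u''),\xi\ra|\lesssim(\sigma\phi+\|\rho\|_*)\,\|u'-u''\|\,\|\xi\| .
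\end{equation}
For the term $Q$ this holds because $Q(u')$ is quadratic in $u'w$, and $|u'w|\lesssim\sigma\sqrt\phi$. The other terms contribute $-\la\rho,(M(u')+\ad u')\xi\ra$ to $\la R(t,u'),\xi\ra$. For them the claim follows from the power series of $a\coth a$ and submultiplicativity.

Next we determine the eigenvalues of $A/2$. They are the squared singular values of the map $\fp\to V$, $\xi\mapsto\xi w$. For the curve $w$ of Section \ref{sec_asy}, Lemma \ref{lem_est}(i) and the min-max principle show that each singular value is either $O(\sqrt\delta)$ or $\asymp\sqrt{\phi_p}$ for some $p\le n$. Up to the action of $K$, which does not affect singular values, both that curve and the present curve $w$ are within $o(\sqrt\phi)$ of $xv$. Hence each eigenvalue $\nu_i$ of $A$ is either \emph{slow}, meaning $\nu_i\lesssim\phi$, or \emph{fast}, meaning $\nu_i\asymp\phi_p$ for some $p<j$.

By definable choice, there is an orthonormal eigenbasis $(\xi_i)$ of $A$ with entries in $\cH$, and $\nu_i\in\cH$. The $\xi_i$ are bounded, so the $|\dot\xi_i|$ are integrable. Put $\omega_i=1$ if $\nu_i$ is slow, and $\omega_i=\sqrt{\phi/\phi_p}$ if $\nu_i\asymp\phi_p$ is fast. In the coordinates $z_i=\la u,\xi_i\ra/\omega_i$ on $\fp$ we have $\|u\|\asymp|z|$ and $\|\xi_i\|\asymp1/\omega_i$, and the equation becomes $\dot z_i=-b_iz_i+f_i(t,z)$ with
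\[
 b_i=\nu_i+\dot\omega_i/\omega_i,\qquad
 f_i=\omega_i^{-1}\big(\la R(t,u),\xi_i\ra+\la u,\dot\xi_i\ra\big).
\]
The solution $z(t)$ stays in a ball $|z|\le C\sigma(t)$. By \eqref{lip}, $f_i$ is Lipschitz on this ball with constant
\[
 \lambda_i=\lambda/\omega_i^2,\qquad\text{where}\quad
 \lambda=C'\Big(\sigma\phi+\|\rho\|_*+\sum_i|\dot\xi_i|\Big)\in\cH
\]
is integrable. Composing $f$ with the nearest point projection onto the ball makes this bound global.

Slow indices are of type (S). For a fast index, $|\dot\omega_i/\omega_i|\prec\phi_p$, so $b_i\asymp\phi_p$. Since $\lambda$ is integrable and $\phi$ is not, $\lambda\prec\phi$ and hence $\lambda_i=\phi_p\lambda/\phi\prec b_i$. Thus fast indices are of type (F) for $\theta=e^{-\eps'\ell_{j-1}}$ with small $\eps'>0$.

If $j=0$, there are no fast indices, and Theorem \ref{thm_ode} shows that $u$ has entries in $\cH$. If $j\geq1$, it gives $\tilde u\in\fp$ with entries in $\cH$ and $\|u-\tilde u\|\lesssim\theta$. Then $\|e^{2u}-e^{2\tilde u}\|\lesssim\theta$ by submultiplicativity. By \eqref{rebase} and $\phi_j\le\phi_{j-1}$, the curve $e^{\tilde u}y$ is an approximation of level $j-1$.
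\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
For (ii), after a right translation we may assume that $x$ solves \eqref{flow} for a vector in normal form. By Lemma \ref{lem_step} we can write $x=ky'$, where $y'=e^uy$ has entries in $\cH$ and $k=he^{-u}$ has finite length. Since $\dot xx^{-1}\in\fp$, we have $\dot k=k\kappa$, where $-\kappa$ is the $\fk$-component of $\dot y'(y')^{-1}$. So $\kappa$ has entries in $\cH$ and is integrable. Theorem \ref{thm_ode} with $b_i=0$ shows that $k$ has entries in $\cH$, and so does $x$.

For (i), we may assume that $\cR$ defines the exponential function, since adding it preserves o-minimality \cite{Spe99}. By (ii), membership in $Z$ is constant for large $t$. For finite $t_0$, the bounded curves $s\mapsto x_v(t_0\pm1/s)$ solve
\[
 dX/ds=\pm s^{-2}\mu(Xv)X .
\]
After truncation to a ball as above, this equation has an integrable Lipschitz constant. So these curves have entries in $\cH$ by Theorem \ref{thm_ode}. Hence membership in $Z$ is also constant on a small interval on either side of $t_0$, and (i) follows by compactness.
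\end{proof}

\section{Applications}\label{sec_app}

We first transfer the results to the flow of $\operatorname{F}$. For $v\neq0$ put $\tau(t)=\int_0^t|x_vv|^2$. Since $\frac d{dt}|x_vv|^2=-2|\mu(x_vv)|^2\geq-C|x_vv|^4$, the function $\tau$ is a diffeomorphism of $[0,\infty)$. The curve defined by $\tilde x(\tau(t))=x_v(t)$ solves $d\tilde x/d\tau=-\operatorname{m}(\tilde xv)\tilde x$. By \cite[Lemma 7.2]{BL}, the negative gradient flow line of $\operatorname{F}$ through a unit vector $v$ is
\[
 \gamma(s)=\tilde x(4s)v\,/\,|\tilde x(4s)v| .
\]

\begin{proof}[Proof of Corollary \ref{corF}]
By scale invariance we may assume that $|v|=1$. Up to a change of parameter, $\gamma$ is a semialgebraic function of $x_v$. Also, the intersection of a subanalytic set with the unit sphere is globally subanalytic. So the first claim follows from Theorem \ref{thmB}(i). The unit tangent is a bounded semialgebraic function of $x_v$. By Theorem \ref{thmB}(ii), its coordinates are eventually monotone.
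\end{proof}

\begin{corollary}\label{cor_proj}
Let $v\in\mathcal S_\beta$, with $\beta=\beta_1/(2|\beta_1|^2)$ if $v$ lies in the null cone. There exist $\tilde g_\infty\in G$ and a curve $\tilde b(\tau)\to\Id$ such that
\[
 \tilde x(\tau)=\begin{cases}
 \tilde b(\tau)\exp\big(-\sum_{j=1}^n\ell_j(\tau)\beta_j\big)\,\tilde g_\infty&\text{if }\beta=0,\\[3pt]
 \tilde b(\tau)\exp\big(-\tau\beta-\sum_{j=2}^n\ell_{j-1}(\tau)\beta_j\big)\,\tilde g_\infty&\text{if }\beta\neq0 .
 \end{cases}
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thmA}, it suffices to show that the old and the new coefficient of each $\beta_j$ differ by a convergent function. If $\beta=0$, then $\tau/t\to|w_0|^2>0$, and this is clear.

Otherwise $w_0=0$. In the notation of Section \ref{sec_asy}, $e^uw=\hat w_1+O(\sqrt\delta)$, and the symmetric map $\beta_1-\frac12\Id$ annihilates $\hat w_1$. Hence
\[
 \tfrac12|x_vv|^2=\la\mu(e^uw),\beta_1\ra+O(\delta).
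\]
By Proposition \ref{prop_length}, the right-hand side differs from $|\beta_1|^2/t$ by an integrable function. So $\tau-2|\beta_1|^2\log t$ converges, and the claim follows.
\end{proof}

The next application gives the exact speed of convergence to the set of minimal vectors.

\begin{corollary}
Let $v_\infty=\lim_{t\to\infty}x_v(t)v$. If $Gv$ is closed, the convergence is exponential. Otherwise
\[
 \lim_{t\to\infty}\sqrt t\;|x_v(t)v-v_\infty|=\sqrt2\,|\beta_1| .
\]
\end{corollary}

\begin{proof}
The first case is Theorem \ref{thmA}(i) with $n=0$. In the second, put $z=x_vv$. The function $|\mu(z)|-|\beta(t)|$ lies in $\cH$ and is integrable by Proposition \ref{prop_length}, so it is $o(1/t)$. Thus $|\mu(z)|^2\sim|\beta_1|^2/t^2$. By l'H\^opital's rule, this relation between elements of a Hardy field can be differentiated. Since $\frac d{dt}|\mu(z)|^2=-4|\dot z|^2$, we get $|\dot z|\sim|\beta_1|/\sqrt{2t^3}$. The direction of $\dot z$ converges, so integration gives the result.
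\end{proof}

Finally, non-oscillation persists when flow lines are compared at different times.

\begin{corollary}
If $\sigma\in\cH$ tends to $+\infty$, then $x_v\circ\sigma$ has entries in $\cH$.
\end{corollary}

\begin{proof}
By the chain rule, composition with $\sigma^{-1}$ is a bijection from the $\cR$-Hardy fields containing $\sigma$ to those containing $\sigma^{-1}$. So $\cH\circ\sigma^{-1}$ is maximal, and it contains the entries of $x_v$ by Theorem \ref{thmB}.
\end{proof}

\appendix
\section{Hardy fields and o-minimal structures}\label{app}

Let $\cR$ be an o-minimal expansion of the real exponential field. \emph{Definable} means definable in $\cR$ with real parameters. We use $C^1$ cell decomposition, definable choice and the basic properties of dimension, for which we refer to \cite{vdD98}.

\begin{definition}
An \emph{$\cR$-Hardy field} is a set $\cH$ of germs at $+\infty$ of real $C^1$ functions which contains $t$, is closed under differentiation, and contains $f(p)$ for all $p\in\cH^m$ and all definable $f:\RR^m\to\RR$.
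\end{definition}

The germs of definable functions are an example, and maximal $\cR$-Hardy fields exist by Zorn's Lemma. Taking for $f$ a characteristic function shows that each $p\in\cH^m$ is eventually inside or eventually outside any given definable set. In particular, $\cH$ is a Hardy field in the usual sense. Its elements are eventually monotone, and the bounded ones have finite length. Any two positive elements satisfy $f\prec g$, $f\asymp g$ or $g\prec f$.

An \emph{$\cH$-set} is a family $Z_t=\{z\in\RR^N:(p(t),z)\in Z\}$ with $Z$ definable and $p\in\cH^m$. An \emph{$\cH$-map} is a family of maps whose graphs form an $\cH$-set. Any first-order statement about finitely many $\cH$-sets is either true for all large $t$ or false for all large $t$. In particular, $\dim Z_t$ is eventually constant. If $Z_t$ is eventually non-empty, definable choice gives $z\in\cH^N$ with $z(t)\in Z_t$.

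\begin{lemma}\label{lem_ext}
Let $\cH$ be maximal. Let $\chi$ be a locally absolutely continuous curve in $\RR^d$ with $\dot\chi=\Phi(t,\chi)$ almost everywhere, where $\Phi$ is an $\cH$-map. Suppose that $\chi(t)\notin Z_t$ for large $t$, whenever $Z_t$ is an $\cH$-set of dimension less than $d$. Then $\chi\in\cH^d$.
\end{lemma}

\begin{proof}
Let $p\in\cH^m$, and take a $C^1$ cell decomposition of $\RR^{m+d}$. The curve $p$ eventually stays in one cell $C\subset\RR^m$. By assumption, $(p,\chi)$ eventually avoids those cells over $C$ whose fibres have dimension less than $d$. The other cells over $C$ are disjoint and open in $C\times\RR^d$. By continuity, $(p,\chi)$ eventually stays in one of them.

Choosing the decomposition so that $\Phi$ is continuous on cells, we see that $\chi$ is eventually $C^1$. Similarly, for each definable $f$ the germ $f(p,\chi)$ is $C^1$, and its derivative is a definable function of $\chi$ and finitely many elements of $\cH$. These germs therefore form an $\cR$-Hardy field. It contains $\cH$, so it equals $\cH$.
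\end{proof}

\begin{corollary}\label{cor_lin}
If $\cH$ is maximal and $b,g\in\cH$, then every solution of $\dot\zeta+b\zeta=g$ lies in $\cH$.
\end{corollary}

\begin{proof}
Since $\cH$ is closed under exponentiation, variation of constants reduces the claim to $b=0$. Then for each $y\in\cH$ the difference $\zeta-y$ has its derivative in $\cH$. So it is eventually zero, or eventually without zeros. If the first case occurs for some $y$, we are done. Otherwise Lemma \ref{lem_ext} applies, because a zero-dimensional $\cH$-set in $\RR$ consists of finitely many elements of $\cH$.
\end{proof}

\end{document}
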